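\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\av}{av}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\anorm}[1]{\Vert #1\Vert_{\rm av}}
\newcommand{\br}[1]{\langle #1\rangle}

\title{Derivation of the Hubbard-Boltzmann equation\\ from the Hubbard model on a finite torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
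The Hubbard-Boltzmann equation is the matrix-valued kinetic equation proposed for weakly interacting spin-$\frac12$ lattice fermions. We derive it, including its principal value spin rotation term, from the unitary dynamics of the Hubbard model in any dimension $d\ge3$. The result holds for all continuous initial data satisfying the Fermi constraint, commuting or not, and for all kinetic times. The system lives on a torus of side $L$, with coupling $\lambda=L^{-d+o(1)}$ and $\lambda L^d\to\infty$ at a specified rate. The band energies carry static random shifts which vanish in the limit. The Hamiltonian is time independent and translation invariant, and there is no dynamical noise. In this regime the resonant collisions form a locally tree-like hypergraph of diverging degree. On it the anticommutation relations yield operator norm bounds at the kinetic time scale, valid in every state, and these control the remainder far from equilibrium.
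\end{abstract}

\section{Introduction}

Since the work of Nordheim \cite{Nord}, fermions with a weak coupling $\lambda$ have been expected to obey a kinetic equation at times of order $\lambda^{-2}$. For the Hubbard model the unknown is a $2\times2$ matrix $W(t,k)$, $k\in\T^d$, with $0\le W\le1$. A formal second order expansion \cite{FLMS} gives the Hubbard-Boltzmann equation
\begin{align}
\partial_tW&=\mathcal C_{\rm diss}[W]-i[H_{\rm eff}[W],W],\label{HB}\\
\mathcal C_{\rm diss}[W](k_1)&=\pi\int dk_2dk_3\,\delta(\Omega)\bigl(\tilde W_1W_3J[\tilde W_2W_4]-W_1\tilde W_3J[W_2\tilde W_4]+{\rm h.c.}\bigr),\nonumber\\
H_{\rm eff}[W](k_1)&=-\frac12\,{\rm p.v.}\!\int dk_2dk_3\,\frac1\Omega\bigl(W_3J[\tilde W_2W_4]+\tilde W_3J[W_2\tilde W_4]+{\rm h.c.}\bigr).\nonumber
\end{align}
Here $k_4=k_1+k_2-k_3$, $W_i=W(k_i)$, $\tilde W=1-W$, $J[M]=\tr M-M$, and $\Omega=\omega(k_1)+\omega(k_2)-\omega(k_3)-\omega(k_4)$, where $\omega$ is the dispersion relation. Lukkarinen, Mei and Spohn \cite{LMS} proved that \eqref{HB} is globally well posed for nearest neighbor hopping in $d\ge3$. Our subject is whether the Schr\"odinger dynamics follows this solution.

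Earlier results concern scalar equations. Erd\H os, Salmhofer and Yau \cite{ESY} obtain the quantum Boltzmann equation under a factorization hypothesis on the evolved state. Benedetto, Castella, Esposito and Pulvirenti \cite{BCEP} prove term-by-term convergence, and Chen and Holmer \cite{CH} give a derivation under a regularity hypothesis. C\'ardenas and Chen \cite{CC} treat small perturbations of a Fermi ball in a different scaling. The closest unconditional result is by Madsen, Nam, Spohn and Tran \cite{MNST}, who confirm a prediction of \cite{LS}. They compute the equilibrium two-point time correlation of spinless lattice fermions for $d\ge4$ and short kinetic times. A truncated hierarchy on a finite lattice is studied in \cite{LPV}. For classical waves, nonlinear kinetic equations have been derived by Deng and Hani \cite{DH1,DH2} and, with noise, by Staffilani and Tran \cite{ST}. We know of no rigorous derivation of \eqref{HB}.

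We prove that \eqref{HB} is the kinetic limit of the Hubbard model for all continuous data and all times, in a joint limit of weak coupling and large volume $V=L^d$. The number of collisions of a given mode with energy mismatch $O(\lambda^2)$ is of order $g^2$, where $g=\lambda V$. We let $g\to\infty$ more slowly than any power of $V$. Arithmetic degeneracies of the lattice energies are removed by small random shifts, which play the role of the generic aspect ratios in \cite{DH1}.

Both restrictions are used in the proof. In particular, we do not treat unshifted energies with $L\to\infty$ taken first. We do not expect that version to hold for all data. In infinite volume the Hartree-Fock term produces spin waves with frequencies of order $\lambda$, governed by the equations whose instabilities are known in neutrino physics \cite{Mor}.

The main difficulty out of equilibrium is that the remainder of a perturbation expansion is evaluated in the unknown evolved state. We bound it in operator norm. In our regime the nearly resonant collisions form locally a tree, and odd operators on different branches anticommute. Their norms therefore add in $\ell^2$, which is the gain needed to reach kinetic times.

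The spin rotation term causes a second difficulty. It collects contributions from about $\log V$ dyadic energy shells, and in a general state each could be of order one for a given mode. We show that, on average over modes and in every state, the microscopic shells see only macroscopic averages. This is first proved for numerical test functions and then transferred to noncommuting observables by a joint weak measurement.

Several ideas come from elsewhere. The tree picture of resonances goes back to \cite{AGKL}, and random band energies are used as an approximation scheme in \cite{Geb}. Norm bounds from anticommutation appear in \cite{HO}. Lemma \ref{disc} adapts the subsampling method of \cite{AVKK}, and Lemma \ref{meas} is in the spirit of \cite{BH}. The fields of Sec.~\ref{sec:cav} are an operator version of the cavity method.

The results are stated in Sec.~\ref{sec:main}. Sections \ref{sec:coll}--\ref{sec:tree} contain the analytic, probabilistic and algebraic estimates. In Sec.~\ref{sec:fast} we remove the rapidly oscillating collisions, and in Sec.~\ref{sec:cav} we construct approximate Heisenberg fields. The proof is completed in Sec.~\ref{sec:proof}. The Appendix treats nearest neighbor hopping.

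\section{Main results}\label{sec:main}

Write $\br t=1+|t|$ and $p_t(x)=\int_{\T^d}dk\,e^{2\pi ix\cdot k-it\omega(k)}$, $x\in\Z^d$.

\begin{assumption}[Dispersion relation]\label{DR}
We have $d\ge3$, the function $\omega:\T^d\to\R$ is smooth and even, and
\[
\norm{p_t}_\infty\le C\br t^{-1},\qquad \norm{p_t}_6\le C\br t^{-5/6}.
\]
\end{assumption}

The Appendix shows that $\omega(k)=-\sum_\nu\cos(2\pi k^\nu)$ satisfies this for every $d\ge3$.

Let $L$ be odd and $V=L^d$. A \emph{mode} is a point $k\in L^{-1}\Z^d/\Z^d$, and $\av_k=V^{-1}\sum_k$. Let $a_k=(a_{k\uparrow},a_{k\downarrow})$ be the annihilation operators of the modes and $n_{x\sigma}$ the occupation numbers of the lattice sites. With independent standard Gaussian variables $\xi_k$, the Hubbard Hamiltonian is
\[
H=\sum_k\omega^L_k\,a_k^*\cdot a_k+\lambda\sum_{x\in(\Z/L\Z)^d}n_{x\uparrow}n_{x\downarrow},\qquad \omega^L_k=\omega(k)+\gamma\xi_k .
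\]

\begin{assumption}[Scaling]\label{scal}
Put $g=\lambda V$ and $\ell=\log\log V$. As $L\to\infty$ we have $\gamma\to0$, $\gamma\ge L^{-a}$ for some fixed $a<1$, and
\[
\ell^4\le\log g\le\ell^{-10}\log V .
\]
\end{assumption}

At first order in $\lambda$ all spins precess together about the total spin. As in \cite{FLMS}, equation \eqref{HB} refers to the frame which rotates with them. If $\mathcal N$ is the particle number and $\mathbf S$ the total spin, the dynamics in this frame is generated by
\[
H'=H-\frac\lambda V\Bigl(\frac{\mathcal N^2}4+\frac{\mathcal N}2-\mathbf S^2\Bigr).
\]
The subtracted term commutes with $H$.

Let $(\hat W_k)_{\sigma\sigma'}=a^*_{k\sigma}a_{k\sigma'}$ and $\hat W(\varphi)=\av_k\varphi(k)\hat W_k$. Given a continuous $W_0$ with $0\le W_0\le1$, let $\rho_0$ be the translation and gauge invariant quasi-free state with $\rho_0(\hat W_k)=W_0(k)$. Set
\[
\br A_t=\rho_0\bigl(e^{i\lambda^{-2}tH'}Ae^{-i\lambda^{-2}tH'}\bigr).
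\]
Let $W$ be the continuous solution of \eqref{HB} with data $W_0$ (Proposition \ref{sol}), and put $W_t(\varphi)=\int dk\,\varphi(k)W(t,k)$. For nearest neighbor hopping, $W$ is the solution of \cite{LMS}.

\begin{theorem}\label{main}
Suppose Assumptions \ref{DR} and \ref{scal} hold. For every continuous $W_0$ with $0\le W_0\le1$ and every $t\ge0$,
\begin{equation}\label{lim1}
\lim_{L\to\infty}\E\av_k\bigl\Vert\br{\hat W_k}_t-W(t,k)\bigr\Vert=0,
\end{equation}
where $\E$ is the expectation over $\xi$. Moreover, for every $\varphi\in C(\T^d)$ and all $\sigma,\sigma'$,
\begin{equation}\label{lim2}
\lim_{L\to\infty}\E\Bigl\langle\bigl|\hat W(\varphi)_{\sigma\sigma'}-W_t(\varphi)_{\sigma\sigma'}\bigr|^2\Bigr\rangle_t=0 .
\end{equation}
\end{theorem}

Thus the limit holds in probability with respect to the band energies, and the empirical Wigner matrix itself becomes deterministic. For rotation invariant observables no change of frame is needed.

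\begin{corollary}\label{cor}
Under the evolution generated by $H$, the expectation of $\tr[\hat W(\varphi_1)\cdots\hat W(\varphi_m)]$ at time $\lambda^{-2}t$ converges in probability to $\tr[W_t(\varphi_1)\cdots W_t(\varphi_m)]$. This holds for all $m$ and all continuous $\varphi_i$.
\end{corollary}

These traces determine $W(t,\cdot)$ up to one $k$-independent rotation. In particular they detect the relative precession generated by $H_{\rm eff}$.

From now on we fix a final time $T$. Constants may depend on $\omega,a,W_0,T$, and $L$ is large. We will use that $\gamma\ge V^{-1/3}$.

\section{Basic properties of the collision operator}\label{sec:coll}

We call the positions $1,\dots,4$ in $(k_1,\dots,k_4)$ \emph{slots}. Choose two distinct slots $i,j\in\{2,3,4\}$ and call the third one \emph{free}. Define
\[
I_v(f,f')(k_1)=\int dk_2dk_3\,e^{iv\Omega}f(k_i)f'(k_j).
\]

\begin{lemma}\label{disp}
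For $\norm f_2,\norm{f'}_2\le1$,
\[
\norm{I_v}_\infty\le C\br v^{-1},\qquad \int_\R\norm{I_v}_\infty dv\le C,\qquad\int_{|v|>S}\norm{I_v}_2\,dv\le CS^{-1/12}.
\]
The same bounds hold with averages over modes in place of integrals, if $|v|\le L^{a'}$ for a fixed $a'<1$.
\end{lemma}

\begin{proof}
Let $p^f_v$ be the inverse Fourier transform of $e^{-iv\omega}f$. Up to a phase and reflections, $I_v$ is the Fourier transform of $p_vp_v^fp_v^{f'}$. This gives the first bound.

By interpolation, the free evolution maps $\ell^{12/7}$ to $\ell^{12/5}$ with norm $C\br v^{-1/6}$. The kernel $|v|^{-5/12}|v-v'|^{-1/6}|v'|^{-5/12}$ is bounded on $L^2(\R)$, by Schur's test with $|v|^{-1/2}$. The $TT^*$ argument therefore yields
\[
\int\br v^{-5/6}\norm{p_v^f}_{12/5}^2\,dv\le C .
\]
The second bound follows from $\norm{I_v}_\infty\le\norm{p_v}_6\norm{p^f_v}_{12/5}\norm{p^{f'}_v}_{12/5}$. The third follows from $\norm{I_v}_2\le\norm{p_v}_\infty\norm{p^f_v}_{12/5}$ and Cauchy-Schwarz.

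On the torus, $p_v$ is replaced by its periodization. For $|v|\le2L^{a'}$ it obeys the same bounds, by non-stationary phase.
\end{proof}

For $q=(k_1,\dots,k_4)$ let $\Omega_q=\omega^L_{k_1}+\omega^L_{k_2}-\omega^L_{k_3}-\omega^L_{k_4}$. Let $\Omega_q'$ be the same sum with the shift in the free slot omitted. Put
\begin{equation}\label{nu}
\nu_q=V^{-2}\int_0^\infty e^{iv\Omega_q'-\gamma^2v^2/2}\,dv .
\end{equation}
Then $|\nu_q|\le2/(\gamma V^2)$ and ${\rm Re}\,\nu_q=\pi V^{-2}\varrho(\Omega'_q)$, where $\varrho$ is the density of $\gamma\xi_k$.

\begin{corollary}\label{disp2}
For all $\xi$, $\alpha\in\R$ and $k_1$,
\begin{equation}\label{row}
V^{-2}\sum_{k_2,k_3}\varrho(\Omega_q'-\alpha)|f(k_i)|\le C\log V\,(\av|f|^2)^{1/2}.
\end{equation}
If $\av\xi_k^2\le2$ and $f=1$, the right side can be replaced by $C$. If $\av\xi_k^2\le2$ and $|f|,|f'|\le1$, the contribution of $v>S$ to $\sum_{k_2,k_3}\nu_qf(k_i)f'(k_j)$ has mean square over $k_1$ at most $CS^{-1/6}+o(1)$.
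\end{corollary}

\begin{proof}
Use the Fourier representation of $\varrho$, and fix $a'\in(a,1)$. The Gaussian factor makes $|v|>L^{a'}$ negligible. The shifts replace $f,f'$ by $fe^{\pm iv\gamma\xi}$, $f'e^{\pm iv\gamma\xi}$, so the first bound of Lemma \ref{disp} gives \eqref{row}. For the other claims write
\[
fe^{iv\gamma\xi}=f+i\gamma\int_0^v\xi fe^{iv'\gamma\xi}dv',
\]
and likewise for $f'$. Apply the remaining two bounds for fixed $v'$. The Gaussian factor makes the integrals against $\gamma\,dv'$ bounded.
\end{proof}

It is convenient to work with the transpose $w=W^{\sf T}$, and with $\hat w_k=\hat W_k^{\sf T}$. Define
\[
A(x,y,z)=yJ[xz]+zJ[xy],\qquad B(w)=A(\tilde w_2,w_3,w_4)+A(w_2,\tilde w_3,\tilde w_4).
\]
The cubic terms in $B$ cancel, so each of its monomials has a free slot. Symmetrizing \eqref{HB} in $k_3,k_4$ and transposing, we obtain
\begin{align}
\partial_tw&=-Kw-wK^*+\pi\int dk_2dk_3\,\delta(\Omega)A(\tilde w_2,w_3,w_4),\label{HB2}\\
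K&=D+iU=\frac12\int_0^\infty dv\int dk_2dk_3\,e^{iv\Omega}B(w),\nonumber
\end{align}
with Hermitian $D$ and $U$.

We use two results of \cite{LMS}. By Proposition 3.1 there, $\delta(\Omega)dk_2dk_3$ is a bounded positive measure depending weakly continuously on $k_1$, whenever $\norm{p_t}_3^3$ is integrable. On trigonometric polynomials it is given by $(2\pi)^{-1}\int dv\,e^{iv\Omega}$. The hypothesis holds here because $\norm{p_t}_3^3\le\norm{p_t}_6^{3/2}$. By Lemma 4.4 there, $A(x,y,z)\ge0$ if $x,y,z\ge0$.

\begin{proposition}\label{sol}
Equation \eqref{HB2} has a unique solution $w\in C^1([0,\infty),C(\T^d))$, and $0\le w\le1$.
\end{proposition}

\begin{proof}
By Lemma \ref{disp}, the right side is a continuous polynomial map on $C(\T^d)$. Hence there is a unique local solution. Define $G_k(t,s)$ by $\partial_tG=-K(t)G$, $G(s,s)=1$. Then
\begin{equation}\label{mild}
w(t)=G(t,0)w(0)G(t,0)^*+\pi\int_0^tdu\,G(t,u)\int\delta(\Omega)A(\tilde w_2,w_3,w_4)(u)\,G(t,u)^*,
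\end{equation}
and the same equation holds with $w$ and $\tilde w$ exchanged. With $G$ held fixed, the Picard iterates of this system for the pair $(w,\tilde w)$ are positive. Thus $0\le w\le1$, and the solution is global.
\end{proof}

Note that $G_k(t,s)=G_k(t,0)G_k(s,0)^{-1}$, and that both factors are $C^2$ in time, uniformly in $k$.

\section{The hypergraph of resonant collisions}\label{sec:graph}

A \emph{quadruple} is a tuple $q$ of modes with $k_1+k_2=k_3+k_4$ and $k_1\notin\{k_3,k_4\}$. Its \emph{frequency} is $E_q=\lambda^{-2}\Omega_q$. It is \emph{degenerate} if $k_1=k_2$ or $k_3=k_4$.

The omitted terms $k_3=k_1$ and $k_4=k_1$ of the interaction are $\lambda/(2V)$ times $\mathcal N^2-\mathcal N$ and $2\mathcal N-\mathcal N^2/2-2\mathbf S^2$. Their sum is $H-H'$, and it counts the terms with four equal modes twice. In the interaction picture and in kinetic time, $H'$ therefore becomes
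\begin{equation}\label{Ht}
H(t)=\frac1{2g}\sum_qe^{itE_q}\sum_{\sigma,\sigma'}a^*_{k_1\sigma}a^*_{k_2\sigma'}a_{k_4\sigma'}a_{k_3\sigma}-\frac1g\sum_kn_{k\uparrow}n_{k\downarrow}.
\end{equation}
Let $\tau_{s,t}$ be its Heisenberg evolution and $\rho_t=\rho_0\circ\tau_{0,t}$. Then $\br{\hat W_k}_t=\rho_t(\hat W_k)$.

The set of four modes of a nondegenerate quadruple is an \emph{edge}. Since $L$ is odd, the edge determines the quadruple up to the obvious eight symmetries. When an edge $e$ is seen from $k\in e$, we put $k$ in slot 1 and write $E_e$ for the frequency. Its contribution to $H(t)$ is
\[
h_e(t)=g^{-1}e^{itE_e}a_k^*\cdot c_e+{\rm h.c.},\qquad c_e=(a_{k_2}^*\cdot a_{k_4})a_{k_3}+(a_{k_2}^*\cdot a_{k_3})a_{k_4}.
\]
We fix the parameters
\[
h=V^{-1/\ell^3},\qquad E_*=h^{-3},\qquad\Delta=g^2/h,\qquad r=\lceil\ell^3\rceil .
\]
Note that $(gE_*)^{C\ell^2}=V^{o(1)}$ for every fixed $C$.

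\begin{lemma}\label{count}
There is an event $\cG$ of probability at least $1-V^{-100}$ on which the following hold.
\begin{enumerate}
\item[(i)] $|\xi_k|\le\log V$ and $\av\xi_k^2\le2$. In particular $|E_q|\le V^3$.
\item[(ii)] Let $I$ be an interval with $|I|\le V^{1/2}$. At most $\log V$ quadruples with $E_q\in I$ have prescribed modes in two given slots. At most $\log V$ degenerate ones have a prescribed mode in a given slot.
\item[(iii)] If $|I|\ge1$, at most $Cg^2|I|$ quadruples with $E_q\in I$ have a prescribed mode in a given slot.
\item[(iv)] For an interval $I=[m/h,(m+1)/h)$, $m\in\Z$, and two slots $i\ne j$, let
$P(k,k')=\Delta^{-1}\#\{q:E_q\in I,\ k_i=k,\ k_j=k'\}$.
Every product of $2r$ such matrices has entries at most $(C\log V)^{2r}/V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) is standard. By (i), polynomially many intervals suffice for the other items.

In (ii) there are at most $V$ candidates, each with at most two further modes. After discarding $O(1)$ of them, they split into $O(1)$ classes in which these modes are disjoint. Given the shifts of the prescribed modes, the events $E_q\in I$ in one class are independent. Each has probability at most $\lambda^2|I|/\gamma$, so the expected count is at most $V^{-1/7}$. A binomial tail bound gives (ii).

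For (iii) and (iv), degenerate quadruples are covered by (ii). For the others choose a free slot different from the slots in question. Number the modes in binary. Classify a quadruple by the first digits in which its free mode differs from each of the other three, and by the values of the free mode at these digits. This gives $O(\log^3V)$ classes. In each class, no mode occurs both in the free slot and in another slot.

Fix a class and condition on the shifts of the non-free modes. Its contribution to $\Delta P$ is a sum of independent nonnegative matrices $M_x$, indexed by the free mode $x$. A change of $\xi_x$ translates all frequencies in $M_x$ equally. Thus (ii) implies an event, determined by the conditioning, on which $M_x$ has row and column sums at most $\log V$ for every value of $\xi_x$. By \eqref{row}, $\sum_x\E M_x$ has row and column sums at most $C\Delta\log V$.

We use the matrix Bernstein inequality \cite{Tropp}. For independent centered $V\times V$ matrices $Y_x$ of norm at most $R$, with $\norm{\sum\E Y_xY_x^*},\norm{\sum\E Y_x^*Y_x}\le\sigma^2$, it states
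\[
\mathbb P\Bigl(\bigl\Vert{\textstyle\sum}Y_x\bigr\Vert\ge u\Bigr)\le2V\exp\Bigl(-\frac{u^2}{2\sigma^2+2Ru/3}\Bigr).
\]
Here $R\le2\log V$ and $\sigma^2\le C\Delta\log^2V$. Summing over classes gives $P=\bar P+P'$ with $\norm{P'}_{2\to2}\le h^{1/2}$. In $\bar P$ each indicator is averaged over the shift of the free mode.

The scalar inequality, applied in the same way to one row sum with $|I|=1$, gives fluctuations $O(g\log^5V)$. The averaged sum is at most $Cg^2$ by Corollary \ref{disp2}. This proves (iii).

By \eqref{row}, $\bar P$ has norm at most $CV^{-1/2}\log V$ from $\ell^1$ to $\ell^2$ and from $\ell^2$ to $\ell^\infty$. All three matrices are bounded by $C\log V$ on $\ell^1$ and $\ell^\infty$. Use
\[
P_1\cdots P_r=P_1'\cdots P_r'+\sum_jP_1\cdots P_{j-1}\bar P_jP'_{j+1}\cdots P'_r
\]
and $h^{r/2}\le V^{-1/2}$. The product maps $\ell^1$ to $\ell^2$ with norm at most $(C\log V)^rV^{-1/2}$. By transposition it does the same from $\ell^2$ to $\ell^\infty$. This proves (iv).
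\end{proof}

From now on we work on $\cG$, and $\E$ includes its indicator. A quantity depending on $k$ is \emph{negligible} if $\E\av_k$ of its size is $O(V^{-c})$ for a fixed $c>0$. This property survives multiplication by $V^{o(1)}$.

For $\cS\subset\R$ consider the quadruples with $\pm E_q\in\cS$. A mode is \emph{$\cS$-regular} if those within distance $10\ell^2$ of it are nondegenerate and form a hypertree, that is, contain no cycle. For $\cS=[-E_*,E_*]$ we simply say \emph{regular}.

\begin{lemma}\label{tree}
If $\cS$ is a nonrandom union of at most ten intervals of length at most $2E_*$, the expected fraction of modes which are not $\cS$-regular is at most $V^{-1/2}$.
\end{lemma}

\begin{proof}
The balls have $V^{o(1)}$ modes by Lemma \ref{count}(iii). If a ball contains a cycle, take a shortest one. Each of its edges has a mode belonging to no other edge of the cycle. Use this mode as the free slot.

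Averaging over the shifts of these modes replaces each indicator by $\lambda^2\int_{\pm\cS}\varrho(\Omega'_q-\lambda^2E)\,dE$. Sum the edges successively, starting from a given mode. By \eqref{row} each contributes at most $Cg^2E_*\log V$. The last edge has two prescribed modes and contributes at most $Cg^2E_*/(\gamma V)$. The latter bound also holds for the expected number of degenerate quadruples at a mode. The total is $V^{-2/3+o(1)}$.
\end{proof}

The next estimate is uniform over test functions, so these may later depend on $\xi$ and on the state.

\begin{lemma}\label{disc}
Let $\varphi$ and $F$ be nonrandom functions bounded by one, with $\varphi$ supported in a unit interval. For nondegenerate $q$ let $t_q=g^{-2}\varphi(E_q)F(k_4)$, and let $\bar t_q$ be its average over $\xi_{k_4}$. Then
\[
\E\sup_{|f|,|f'|\le1}\av_{k_1}\Bigl|\sum_{k_2,k_3}(t_q-\bar t_q)f(k_2)f'(k_3)\Bigr|^2\le Cg^{-1/4}.
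\]
The same holds for the other choices of the free slot.
\end{lemma}

\begin{proof}
The inner sum is bounded. It therefore suffices to bound the expected supremum of
$V^{-1}\sum_q(t_q-\bar t_q)f_1(k_1)f_2(k_2)f_3(k_3)$
over $f_i$ with values $\pm1$.

Let $\mathcal A$ be a random set containing each mode independently with probability $p=g^{-2/3}$. The sum equals $p^{-3}(1-p)^{-1}$ times the average over $\mathcal A$ of its restriction to $k_1,k_2,k_3\in\mathcal A$, $k_4\notin\mathcal A$. Condition on $\mathcal A$ and on the shifts in $\mathcal A$. The restricted sum is then a sum of independent centered variables indexed by $x=k_4$, and there are only $8^{|\mathcal A|}$ choices of the $f_i$.

Let $n_x$ count the restricted quadruples with $k_4=x$ and $\varphi(E_q)\ne0$. Symmetrization and the sub-Gaussian maximal inequality bound the expected supremum of the restricted sum by
\[
Cg^{-2}(pV)^{1/2}\Bigl(\sum_x\E n_x^2\Bigr)^{1/2}.
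\]
By Lemma \ref{count}(ii),(iii), $\E n_x^2\le C(p^6g^4+p^3g^2\log V)\le C\log V$; the complement of $\cG$ contributes $O(V^{-96})$. The resulting bound is $Cg^{-1/3}(\log V)^{1/2}$.
\end{proof}

For $\varphi$ supported in $[-2E_*,2E_*]$, a Taylor expansion of $\varrho$ gives
\begin{equation}\label{tbar}
\bar t_q=\pi^{-1}\Bigl(\int\varphi\Bigr)F(k_4)\,{\rm Re}\,\nu_q+O(V^{-3}).
\end{equation}

\section{Operator bounds on hypertrees}\label{sec:tree}

Odd operators $Z_i$ acting on disjoint sets of modes anticommute with each other and with each other's adjoints. For $Z=\sum_iZ_i$ this gives
\begin{equation}\label{anti}
\{Z,Z^*\}=\sum_i\{Z_i,Z_i^*\},\qquad\norm Z^2\le2\sum_i\norm{Z_i}^2 .
\end{equation}

Iterating the Heisenberg equation for $a_k$ produces rooted ternary trees. Each line carries a mode. Each vertex $v$ carries a quadruple $q_v$, whose first slot is the line above $v$, and a time integral. The leaves form a word in creation and annihilation operators. We fix all spin indices, at a cost $C^n$ for $n$ vertices.

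A \emph{window tree} of order $n$ and scale $\eta\in\{h,1\}$ is the sum of this word over all labelings with a given root, with weights
\[
\prod_v\frac\eta g\,\theta_v(q_v).
\]
Here $|\theta_v|\le1$, and $\theta_v$ vanishes unless $E_q$ lies in a given interval $[m_v/\eta,(m_v+1)/\eta)$, its \emph{window}. We also allow \emph{local} vertices, which come from even one-mode terms of the Hamiltonian. They have weight at most $C\eta$, and all their lines carry the same mode.

\begin{lemma}\label{wind}
Consider a tree of order $n\ge1$ whose times range over an interval of length at most $C\eta$. Up to an error $O(V^{-17})$, it is an integral of window trees with respect to a nonrandom measure of total mass at most $(Cn\log V)^{Cn}$.

This remains true if the integrand contains factors $G_k(u,u')$, indicators of time intervals and factors $e^{-\mu(u-s)}$. The dependence on the final time $t$ can be taken to be a factor $e^{i\beta t}$, with $\beta$ one of the integration variables.
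\end{lemma}

\begin{proof}
Smooth each indicator, including those ordering the times, on the scale $V^{-20n}$. There are at most $V^{2n}$ labelings, so the error is as stated. The smoothed indicators have Fourier transforms of $L^1$ norm $O(n\log V)$. The transform of $e^{-\mu|u-s|}$ has bounded $L^1$ norm. After a $C^2$ periodic extension, $G_k(\cdot,0)^{\pm1}$ have Fourier coefficients $O(\br m^{-2})$, uniformly in $k$.

Insert these representations. The time integrals now factorize, and the one at $v$ is bounded by $C\eta/\br{\eta(E_{q_v}-\alpha_v)}$ for some $\alpha_v$. Splitting it into windows in $[-V^3,V^3]$ costs $C\log V$.
\end{proof}

\begin{lemma}\label{pattern}
Let $k$ be $\cS$-regular, where $\cS$ contains all windows below. Consider trees of depth at most $3\ell^2$ and order at most $n\ge2$, and put $\kappa=n^{Cn}$.
\begin{enumerate}
\item[(a)] A window tree of order $n'$ rooted at $k$ has norm at most $\kappa\eta^{n'/2}$.
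\item[(b)] Let $\eta=1$. Let $Q_y$ be the product of a window tree rooted at $y$ with one creation or annihilation operator at $y$, and let $Q'_y$ be a second such family. Then for $|\varsigma_y|\le1$,
\begin{equation}\label{comm}
\Bigl\Vert\Bigl[\sum_y\varsigma_yQ_y,Q'_k\Bigr]\Bigr\Vert\le\kappa,\qquad\norm{[Q_y,Q_k']}\le\kappa/g\quad(y\ne k).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Sort the labelings by their pattern of coinciding modes. There are at most $n^{Cn}$ patterns. A pattern is an abstract rooted hypertree, each edge $f$ of which is used by $m_f\ge1$ vertices, and we sum over its injective embeddings.

Reorder the word mode by mode. The sign depends only on the pattern. Each vertex changes the parity at each of its four modes. Hence the factor at a mode other than the root has the parity of the number of uses of edges containing it.

Color the actual edges independently and uniformly by the abstract edges, and keep only the embeddings which respect the colors. Each injective embedding is kept with the same probability, at least $n^{-Cn}$. For a fixed coloring injectivity is automatic, so the sums over different branches factorize.

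Sum from the leaves toward the root. For an abstract edge $f$ with a fixed parent mode there are at most $Cg^2/\eta$ choices. The corresponding operators beyond the parent mode have disjoint supports and parity $m_f$. If $m_f=1$, then \eqref{anti} gives the factor $C\eta^{1/2}$. If $m_f\ge2$, the triangle inequality gives
\[
C(g^2/\eta)(\eta/g)^{m_f}\le C\eta^{m_f/2}.
\]
Local vertices give $C\eta$ and preserve parities. This proves (a).

In (b) the operators are even, so only intersecting trees contribute to the commutators. Their union is again a pattern rooted at $k$, with the same parity property, and the argument above applies. If $y\ne k$ is prescribed, one edge on the path from $k$ to $y$ has a single choice. It then contributes $O(1/g)$.
\end{proof}

For a family of operators $m_x$ put $\anorm m^2=\norm{\av_x(m_x^*m_x+m_xm_x^*)}$.

\begin{lemma}\label{meas}
Let $t(x;y,y')$ be a real kernel, vanishing for $y=y'$, such that
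\[
\av_x\Bigl|\sum_{y,y'}t(x;y,y')f(y)f'(y')\Bigr|^2\le\delta\quad\text{whenever }|f|,|f'|\le1.
\]
Let $Q_y,Q_y'$ be even Hermitian operators of norm at most one, and $m_x=\sum_{y,y'}t(x;y,y')Q_yQ'_{y'}$.
\begin{enumerate}
\item[(a)] If $Q_y$ and $Q_y'$ act on the mode $y$ only, then $\anorm m^2\le32\delta$.
\item[(b)] Suppose that \eqref{comm} holds, with $\kappa\ge1$, for all $k$ and all pairings of the two families. Suppose also that $\sum_{y,y'}|t|\le C$, and that the terms containing a given mode contribute at most $\delta$ to this sum. Then for $0<\vartheta<1$,
\[
\anorm m^2\le C(\delta\vartheta^{-4}+\kappa\vartheta+\kappa/g).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), split the modes randomly into two sets. Then $m_x$ is four times the average of its restriction to $y$ in the first set and $y'$ in the second. The operators in the restriction commute, and the spectral theorem applies.

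For (b), label the members of both families by $i$. Attach to each an auxiliary spin with Pauli matrices $\sigma_i^{1},\sigma_i^2,\sigma_i^3$, prepared in the state $\sigma^1_i=1$. Let $\mathcal U=\exp(i\vartheta\sum_i\sigma_i^3Q_i)$, and let $\Phi(\cdot)$ be the expectation of $\mathcal U^*(\cdot)\mathcal U$ over the auxiliary spins. This map is unital and positive. We claim that for four distinct indices
\begin{equation}\label{weak}
\Phi(\sigma^2_{i_1}\cdots\sigma^2_{i_4})=(2\vartheta)^4\,{\rm Sym}(Q_{i_1}\cdots Q_{i_4})+O(\kappa\vartheta^5),
\end{equation}
where Sym is the average over orderings.

Let $\mathcal U_\varsigma$ be $\mathcal U$ with the $\sigma^3_i$ replaced by signs $\varsigma_i$. The left side of \eqref{weak} is the average over signs of $\varsigma_{i_1}\cdots\varsigma_{i_4}\mathcal U_\varsigma^*\mathcal U_{\varsigma'}$, where $\varsigma'$ has these four signs reversed. Pass to the interaction picture with respect to the terms with other indices. By \eqref{comm} this changes each of the four operators by $O(\kappa\vartheta)$. In the Dyson series, the average over the four signs removes all orders below four. Up to $O(\kappa\vartheta^5)$, the fourth order is that of $\exp(-2i\vartheta\sum_{b=1}^4\varsigma_{i_b}Q_{i_b})$. This proves \eqref{weak}.

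The $\sigma_i^2$ commute, so the hypothesis holds as an operator inequality with them in place of $f,f'$. Apply $\Phi$ to it. Terms with a repeated mode have total weight $O(\delta)$. In the other terms use \eqref{weak}, and reorder the factors at a cost $O(\kappa/g)$.
\end{proof}

\section{Removal of the fast collisions}\label{sec:fast}

Let $\tilde H(t)$ consist of the edges with $|E_e|\le E_*$, the last term of \eqref{Ht}, and $\sum_ka_k^*\cdot U_k(t)a_k$. Let $\tilde\tau$ be its evolution.

The anticommutation relations give
\[
\{c_{e\sigma},c_{e\sigma'}^*\}=B_e(\hat w)_{\sigma\sigma'},
\]
where $B_e(\hat w)$ is $B$ evaluated at $\hat w_{k_2},\hat w_{k_3},\hat w_{k_4}$. Define
\[
M_k=g^{-2}\sum_{e\ni k,\ |E_e|>E_*}E_e^{-1}B_e(\hat w).
\]
Then $\norm{M_k}\le C\log V$.

\begin{proposition}\label{fast}
Let $I=[s,t]\subset[0,T]$ with $|I|\le h$. Up to negligible errors, uniformly in $I$,
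\begin{align*}
&\norm{\tau_{s,t}(a_k)-a_k}+\norm{\tilde\tau_{s,t}(a_k)-a_k}\le h^{1/3},\\
&\bigl\Vert\tau_{s,t}(a_k)-\tilde\tau_{s,t}(a_k)+i|I|(M_k-U_k(s))a_k\bigr\Vert\le h^{5/4}.
\end{align*}
\end{proposition}

\begin{proof}
Put $b=\lceil200\ell^3\rceil$, $m=8r+3$ and $n_*=20bm$. By Assumption \ref{scal}, $(gn_*\log V)^{Cn_*}=h^{-o(1)}$. We write $\preceq$ for inequalities which hold up to such a factor.

Let $a^{(n)}(t,s)$ be the $n$-th term of the Picard series of $a_k$ for $H$. Then
\begin{equation}\label{rem}
\tau_{s,t}(a_k)=\sum_{n\le n_*}a^{(n)}(t,s)+\int_s^t\tau_{s,u}\bigl(i[H(u),a^{(n_*)}(t,u)]\bigr)du .
\end{equation}
The same formula holds for $\tilde H$, and Steps 1 and 2 apply to both. We decompose by Lemma \ref{wind} with $\eta=h$. Summing absolute values at one vertex costs at most $Cg$.

\emph{Step 1: intermediate orders.} We claim that $\norm{a^{(n)}}\preceq h^{\min(n,3)/2}$ for $1\le n\le n_*$, up to a negligible error.

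For $n\le2$ this follows from Lemmas \ref{pattern}(a) and \ref{tree}. For $n\ge3$, the tree has a vertex which together with its descendants forms a subtree of order between 3 and 7. Apply Lemma \ref{pattern}(a) to this subtree, and the triangle inequality to the other vertices. The latter sum is given by a matrix with row and column sums $\preceq1$. Hence the irregular roots of the subtree give a negligible contribution.

\emph{Step 2: the remainder.} The commutator in \eqref{rem} adds one vertex without a time integral. It is thus a combination of window trees of order $n_*+1$ with mass $\preceq V^3$. We show that each of them has norm $\preceq V^{-20}$, for every root.

This is clear if there are $b$ local vertices, since each gives a factor $Ch$. Otherwise consider two kinds of \emph{pieces}. A \emph{cherry} is a nonlocal vertex with three leaves. A \emph{segment} is a chain of $m$ nonlocal vertices, each with two leaves. If there are fewer than $b$ cherries, there are fewer than $2b$ branching vertices. The remaining vertices then form at most $5b+1$ chains. In either case the tree contains $b$ disjoint pieces.

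Reorder the word so that the leaves of each piece are adjacent, in an order specified below. The anticommutation relations produce at most $(2n_*+3)!$ terms. In each, some pairs of leaves are deleted and forced to carry equal modes.

Suppose that a term has at least $60\ell^3$ such pairs. Order the vertices from the root downward, and assign each pair to the later of its vertices. At least $20\ell^3$ vertices receive a pair. Each of these is local, degenerate, or has two prescribed slots. By Lemma \ref{count}(ii) it gives a factor $\preceq h$. The triangle inequality now yields $h^{20\ell^3}=V^{-20}$.

In the other terms at least $80\ell^3$ pieces contain no deleted leaf. We sum over their internal labels first, with their end modes fixed. It suffices to gain $h^{1/2}$ from each of them. For odd words $\pi$ with coefficients $c_\pi$ we have
\begin{equation}\label{overlap}
\Bigl\Vert\sum c_\pi\pi\Bigr\Vert^2\le2\sum_{\pi,\pi'\text{ sharing a mode}}|c_\pi||c_{\pi'}|.
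\end{equation}
For a cherry, \eqref{overlap} and Lemma \ref{count}(ii),(iii) give the gain.

For a segment, fix the end modes $k,k'$ and the mode $x$ of one leaf of the middle vertex. Place this leaf first. The remaining word is odd. Normalize each vertex by $\Delta^{-1}$. By Lemma \ref{count}(iv), each half of the segment has mass $\preceq V^{-1}$ between any two given modes. Thus the total mass for given $k,k',x$ is $\preceq V^{-2}$.

Now prescribe also the mode of one further leaf. The matrix of the corresponding vertex then has row and column sums at most $\log V/\Delta$. A half containing this vertex still has $2r$ consecutive unrestricted vertices on one side of it. If instead it is the middle vertex, both halves are unrestricted. In both cases the mass becomes $\preceq hV^{-2}$.

By \eqref{overlap} the norm for given $k,k',x$ is $\preceq h^{1/2}V^{-2}$. Summing over $x$ and $k'$ gives $h^{1/2}$, as required.

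\emph{Step 3: the first two orders.} It remains to compare these for $H$ and $\tilde H$. Second order terms with a local vertex are $\preceq h^{3/2}$, up to negligible errors, by the proof of Lemma \ref{pattern}(a). The first order local terms differ by $i|I|U_k(s)a_k+O(h^2)$.

For the other terms divide the frequency axis into blocks $[jE_*,(j+1)E_*)$. For each pair of blocks, irregular roots are treated by the triangle inequality. The bounds for the pairs sum to $V^{o(1)}$, so by Lemma \ref{tree} their total is negligible. Degenerate quadruples occur only at such roots.

At first order the time integral is at most $2/|E_e|$. By \eqref{anti}, a block outside $[-E_*,E_*]$ contributes $O(E_*^{-1/2}/|j|)$. The sum is $\preceq h^{3/2}$.

At second order, with two different edges of frequencies $E,E'$, the time integral is a second divided difference of an exponential. It is at most
\[
C(u_++1/h)^{-1}(u_-+1/h)^{-1},
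\]
where $u_+$ and $u_-$ are the largest and smallest of $|E|,|E'|,|E+E'|$. Applying \eqref{anti} twice bounds a pair of blocks by the $L^2$ norm of this function on their product. Summing over the pairs not contained in $[-E_*,E_*]^2$ gives $C\log^2V\,((h/E_*)^{1/2}+1/E_*)\preceq h^2$.

Finally, an edge with $|E_e|>E_*$ used twice contributes
\[
-g^{-2}\int_s^tdu\int_s^udu'\,e^{iE_e(u-u')}B_e(\hat w)a_k=-g^{-2}\Bigl(\frac{i|I|}{E_e}+O(E_e^{-2})\Bigr)B_e(\hat w)a_k .
\]
The sum over such edges is $-i|I|M_ka_k+O(1/E_*)$.
\end{proof}

\section{The cavity fields}\label{sec:cav}

In this section only edges with $|E_e|\le E_*$ belong to the hypergraph. We work on a time slice $[s_0,s_1]$ of length at most $T_0$, where $T_0$ is a small constant fixed in Lemma \ref{bounds}.

A \emph{profile} consists of an integer $n_0\ge0$ and times $T\ge t_0\ge t_1\ge\dots$, with $t_j=s_1$ for $j\ge n_0$. It does not depend on $L$. Constants may depend on the profile, but they are uniform over profiles with $n_0=0$.

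Put $j_*=\lceil\ell^2\rceil$. Let $\mu_j=0$ for $j<j_*$ and $\log\mu_{j_*+i}=(17/16)^i$ for $i\ge0$. Let $N$ be the first index with $\mu_N\ge V^{10}$. Then $N=j_*+O(\ell)$. Define
\[
\chi_j(u,s)=\mathbf 1(u\le t_j)\,e^{-\mu_j(u-s)}\quad(j<N),\qquad\chi_N=0 .
\]
The damping at the last levels will allow us to terminate the expansion.

Call a root $k$ \emph{good} if every mode within distance $N+1$ of it is regular. The indicator of the other roots is negligible. For a mode $x$ at depth $j$ below a good root, $s\in[s_0,s_1]$ and $s\le t\le T$, define recursively
\begin{equation}\label{X}
X^j_x(t,s)=G_x(t,s)a_x-\frac ig\sum_e\int_s^tG_x(t,u)\chi_j(u,s)e^{iuE_e}c_e[X^{j+1}(u,s)]\,du .
\end{equation}
The sum runs over the edges at $x$ other than its parent edge. The notation $c_e[X]$ means that the three operators in $c_e$ are replaced by the fields $X$. The same formula defines $X^j_x$ for any regular $x$ when no edge is excluded.

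Write $X^j_x(t,s)=G_x(t,s)Y(t)$, and let $b_j$ be the supremum over $x,\alpha,t$ of
\begin{equation}\label{bnorm}
\Bigl\Vert\int_s^te^{i\alpha u}\dot Y(u)\,du\Bigr\Vert .
\end{equation}
Put $\delta_j=\min(t_j-s,1/\mu_j)$. Fourier transforms in time always refer to restrictions to $[s,T]$.

\begin{lemma}\label{bounds}
If $T_0$ is small enough, the following hold.
\begin{enumerate}
\item[(a)] We have $b_j\le1$ for $j\ge n_0$, $b_j\le C$ for all $j$, and $\norm{Y(t)-Y(t')}\le C|t-t'|^{1/8}$. Removing one edge at $x$ changes $Y$ by $O(1/g)$ in the norm \eqref{bnorm}. The terms with more than $n$ vertices sum to $O(2^{-n})$ in this norm.
\item[(b)] There is $\Lambda=h^{-o(1)}$ with the following property. If the letters $a_y,a_y^*$ in the polynomial $X^0_k$ are perturbed by arbitrary operators of norm at most $1/\Lambda$, then $X^0_k$ remains bounded by $C$. Its first and second derivatives in this ball are $O(\Lambda)$ and $O(\Lambda^2)$.
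\end{enumerate}
\end{lemma}

\begin{proof}
Integration by parts bounds the Fourier transform of $X^{j+1}$ by $C(1+b_{j+1})/\br\alpha$. That of $\chi_j\mathbf 1_{[s,t]}$ is at most $C/(\delta_j^{-1}+|\alpha|)$. Let $F_j$ be the convolution of the latter function with four copies of $\br\alpha^{-1}$. It is comparable at points at distance one. By Young's inequality,
\begin{equation}\label{F}
\norm{F_j}_2+\norm{F_j}_{6/5}\le C\delta_j^{1/8},\qquad F_j(\alpha)\le C\br\alpha^{-1}\log^4(2+|\alpha|).
\end{equation}
The edge $e$ contributes at most $Cg^{-1}(1+b_{j+1})^3F_j(E_e+\alpha)$ to \eqref{bnorm}. By \eqref{anti} and Lemma \ref{count}(iii),
\[
b_j\le C_0\delta_j^{1/8}(1+b_{j+1})^3,
\]
with $C_0$ independent of the profile. We choose $T_0$ so that $16C_0T_0^{1/8}\le1$, after enlarging $C_0$ to cover the next lemma. This gives the bounds on $b_j$. Restricting $\chi_j$ to $[t,t']$ gives the H\"older bound.

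The same estimates hold if $1/g$ is replaced by $z/g$ with $|z|\le2$, in both $X$ and its formal adjoint. Cauchy's estimate in $z$ gives the last claim of (a).

For (b) use the Wiener norm on $[s,T]$. It is the infimum of $\int\norm{d\mathfrak m}$ over representations $\int e^{i\beta t}d\mathfrak m(\beta)$, and it is submultiplicative. The total variation of $\dot Y$ is at most $V^C$. Its Fourier transform is therefore at most $\min(b_j,V^C/|\alpha|)$, and $X^j$ has Wiener norm $O(\log V)$.

The map $F\mapsto\int_s^t\chi_je^{iuE}F\,du$ sends $e^{i\beta u}$ to a function of Wiener norm $O(\log(2+|E+\beta|)/\br{E+\beta})$ when $\mu_j=0$. The damping factor has Wiener norm at most one. Summing absolute values over $e$, a perturbation of size at most one is amplified by at most $g\log^CV$ at each level. We may take $\Lambda=(g\log^CV)^{N+1}$. The derivative bounds follow from Cauchy's estimate.
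\end{proof}

Errors propagate through the linearization of \eqref{X}, namely
\begin{equation}\label{Z}
Z_x(t)=G_x(t,s)S_x(t)-\frac ig\sum_e\int_s^tG_x(t,u)\chi_je^{iuE_e}c'_e[X;Z](u)\,du .
\end{equation}
Here $c_e'[X;Z]$ is the sum of the three terms obtained by replacing one factor in $c_e[X]$ by $Z$. The remaining factors may be any fields obeying Lemma \ref{bounds}(a).

The sources $S_x$ are odd. We call them \emph{private} for a given root if each $S_x$ acts only on $x$, its descendants, and possibly some modes outside the tree which no other source uses. For a vector $\phi$ put $|Z|_\phi^2=\norm{Z\phi}^2+\norm{Z^*\phi}^2$.

\begin{lemma}\label{prop}
Let $\phi_k$ be unit vectors, and let $\av_k$ be restricted to good roots for which the sources are private. Suppose that $|\hat S_x(\alpha)|_{\phi_k}\le\mathfrak s^j_x(\alpha)$ whenever $x$ has depth $j\ge1$ below $k$. Then
\[
\bigl(\av_k|Z_k(t)|^2_{\phi_k}\bigr)^{1/2}\le C\bigl(\av_k|S_k(t)|^2_{\phi_k}\bigr)^{1/2}+C\sum_{j=1}^N\pi_j\norm{\mathfrak s^j}_*,
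\]
where
\[
\norm{\mathfrak s}_*^2=\av_x\int\br\alpha^{1/2}\mathfrak s_x(\alpha)^2d\alpha,\qquad\pi_j=\prod_{i<j}C_0\delta_i^{1/8}(1+b_{i+1})^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{anti}, $|\cdot|_\phi^2$ is additive over the edges at $x$. If $X,X'$ are odd and act on modes disjoint from those of $Z$, they can be moved to the left. Hence $|XZX'|_\phi\le\norm X\norm{X'}|Z|_\phi$.

We may take the majorants even in $\alpha$. Suppose that $\mathfrak z^{j+1}_y$ majorizes the Fourier transform of $G^{-1}Z_y$ at depth $j+1$. After the $t$-integration, a majorant at depth $j$ is
\begin{align*}
\mathfrak z^j_x(\alpha)&=\mathfrak s^j_x(\alpha)+C\br\alpha^{-1}\bigl(\mathcal I_x(\alpha)+\mathcal I_x(-\alpha)+\mathcal I_x(0)\bigr),\\
\mathcal I_x(\alpha)^2&=(1+b_{j+1})^4g^{-2}\sum_{e\ni x}\sum_{y\in e\setminus\{x\}}(F_j*\mathfrak z^{j+1}_y)(E_e-\alpha)^2 .
\end{align*}
These numbers do not depend on the root. Average over $x$, and sum first over the edges containing $y$. By Lemma \ref{count}(iii), Young's inequality and \eqref{F},
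\[
\av_x\mathcal I_x(\alpha)^2\le C(1+b_{j+1})^4\delta_j^{1/4}\av_y\norm{\mathfrak z_y^{j+1}}_{3/2}^2 .
\]
By H\"older's inequality the last average is at most $C\norm{\mathfrak z^{j+1}}_*^2$. This gives the recursion for $\norm{\mathfrak z^j}_*$. At the root, the integral in \eqref{Z} is bounded by $C\mathcal I_k(0)$.
\end{proof}

Our choices of $T_0$ and $\mu_j$ give
\begin{equation}\label{pi}
\pi_j\le C2^{-j}\quad\text{for all }j,\qquad\pi_j\le C2^{-j_*}(\log V)^C\mu_j^{-2}\quad\text{for }j\ge j_* .
\end{equation}
We call a quantity \emph{tiny} if it is $O((\log V)^{-A})$ for every $A$. For example, $2^{-j_*}$ and $e^{C\ell^3}g^{-c}$ are tiny.

\subsection*{The residual}

We compute $Z_k=\partial_sX^0_k+i[\tilde H(s),X^0_k]$. For $x$ below the root, define $Z_x$ in the same way, keeping only the terms of $\tilde H$ which act on $x$ and its descendants.

We have $\partial_sG=G(D+iU)$, and the term $iU$ cancels against the quadratic part of $\tilde H$. For $j<N$, the derivative of the lower limit in \eqref{X} cancels the action of the edges on $a_x$. The remaining action of $h_e$ is on $c_e[X]$. For every child $y$,
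\begin{equation}\label{car}
\{X_{y\sigma}(u,s),a_{y\sigma'}\}=0,\qquad\{X_{y\sigma}(u,s),a^*_{y\sigma'}\}=G_y(u,s)_{\sigma\sigma'},
\end{equation}
because the integral in \eqref{X} acts on other modes. Thus $\{c_e[X],c_e\}=0$. We find that $Z$ solves \eqref{Z}, with the private sources
\begin{align}
S_x(t)&=\bigl(D_x(s)-\Sigma_x(t)\bigr)a_x+\mu_j\bigl(Y(t)-a_x\bigr)+O(1/g)\qquad(j<N),\label{S}\\
\Sigma_x(t)&=g^{-2}\sum_e\int_s^t\chi_j\,e^{i(u-s)E_e}G_x(u,s)^{-1}\{c_e[X(u,s)],c_e^*\}\,du .\nonumber
\end{align}
The term $O(1/g)$ comes from the last term of \eqref{Ht} and is constant in $t$. At depth $N$ the source is constant in $t$ and of norm $O(gE_*)$. By \eqref{F},
\begin{equation}\label{Sig}
\norm{\Sigma_x(t)}+\br\alpha\norm{\hat\Sigma_x(\alpha)}\le\log^CV .
\end{equation}

Each component of the anticommutator in $\Sigma_x$ is a finite sum of expressions
\begin{equation}\label{QQ}
\prod_{y}Q_y+\prod_y(G_y-Q_y),
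\end{equation}
where $y$ runs over the three children. Here $Q_y$ is a component of $X_ya_y^*$ or $X_y^*a_y$, and $G_y$ is the corresponding number in \eqref{car} or its conjugate. The cubic terms cancel. Every remaining monomial thus has a slot carrying only a nonrandom number, which we take as its free slot.

At $u=s$ this is an expansion of $B_e(\hat w)$. Using these free slots in \eqref{nu}, monomial by monomial, define
\[
\hat D_x=\frac12\sum_{q:\,k_1=x}{\rm Re}\,\nu_q\,B_q(\hat w),\qquad\hat U_x=\frac12\sum_{q:\,k_1=x}{\rm Im}\,\nu_q\,B_q(\hat w).
\]
These sums run over all nondegenerate quadruples, of any frequency.

\begin{lemma}\label{mem}
Let $j<j_*$. There are operators $\Sigma^j_x(t)$, independent of the root and obeying \eqref{Sig}, which differ from $\Sigma_x(t)$ at depth $j$ by a tiny amount in norm. Moreover, $\E\anorm{\Sigma^j(t)-\hat D}^2$ is tiny, uniformly for $\min(t,t_j)-s\ge E_*^{-1/2}$.
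\end{lemma}

\begin{proof}
Write the anticommutator in the form \eqref{QQ} and expand. Then restore all excluded edges at $x$ and at its children, and keep only the terms of each field with at most $j_*$ vertices. Set $Q_y=0$ at irregular modes. This defines $\Sigma^j_x$. By Lemma \ref{bounds}(a) and \eqref{F}, the change is at most $(2^{-j_*}+1/g)\log^CV$.

Apply Lemma \ref{wind} to the truncated fields, and expand the factors $G$ in Fourier series in $u$. Each monomial becomes a mixture, of mass $e^{C\ell^3}$, of terms $e^{i\beta u}F(k_4)Q_{k_2}Q'_{k_3}$ times a bounded function of $x$; the other free slots are similar. By Lemma \ref{pattern}, the Hermitian and anti-Hermitian parts of $Q,Q'$ are bounded by $\kappa=e^{C\ell^3}$ and satisfy \eqref{comm}.

The integral over $u$ gives a function of $E_q$ bounded by $C/\br{E_q+\beta}$. Split it into unit windows, at a cost $C\log V$. In each window apply Lemma \ref{disc} and Lemma \ref{meas}(b) to the kernel $t_q-\bar t_q$, with $\vartheta=g^{-1/25}$. The terms containing a given mode other than $x$ have weight $O(g^{-2}\log V+1/(\gamma V))$, so the lemma applies. We may therefore replace $t_q$ by \eqref{tbar}. The total error is $e^{C\ell^3}g^{-c}$, which is tiny.

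Undoing the decompositions gives
\[
\int_s^{\min(t,t_j)}\frac{2\sin(E_*(u-s))}{u-s}\,\mathcal B_x(u)\,du .
\]
Here $\mathcal B_x(u)$ is the sum over $q$ of the monomials at time $u$, with weights ${\rm Re}\,\nu_q/(2\pi)$. These weights have a bounded sum, so $\mathcal B_x$ is H\"older continuous in norm by Lemma \ref{bounds}(a). The Dirichlet integral is thus $\pi\mathcal B_x(s)+O(E_*^{-c})$. Finally, $\pi\mathcal B_x(s)=\hat D_x$ apart from the irregular modes, whose contribution is negligible.
\end{proof}

Let $\cP$ be a partition of $\T^d$ into equal dyadic cubes $P$. For a state $\rho$ write $\norm A_\rho^2=\rho(A^*A)$, summed over matrix entries. Define
\[
\beta_\cP(\rho,s)^2=\E\sum_{P\in\cP}|P|\,\Bigl\Vert\av_{k\in P}\bigl(\hat w_k-w(s,k)\bigr)\Bigr\Vert_\rho^2,\qquad\beta_\cP(s)=\limsup_{L\to\infty}\beta_\cP(\rho_s,s),
\]
where $\av_{k\in P}$ is the normalized average over the modes in $P$.

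\begin{lemma}\label{mf}
There are numbers $\epsilon_\cP$, tending to zero with the mesh of $\cP$, such that for all $s\le T$ and all states $\rho$, possibly depending on $\xi$,
\[
\Bigl(\E\av_x\bigl[\norm{\hat D_x-D_x(s)}_\rho^2+\norm{M_x-U_x(s)}_\rho^2\bigr]\Bigr)^{1/2}\le C\beta_\cP(\rho,s)+\epsilon_\cP+o(1).
\]
\end{lemma}

\begin{proof}
Split $M_x$ into unit windows and use Lemmas \ref{disc} and \ref{meas}(a). The weights $1/|E|$ sum to $O(\log V)$. We may thus average each coefficient over its free shift, with a tiny error. The average of $g^{-2}E_q^{-1}\mathbf 1(|E_q|>E_*)$ is ${\rm Im}\,\nu_q+O(V^{-3})$. Hence $M$ can be replaced by $\hat U$.

It remains to compare $\hat D+i\hat U$ and its adjoint with $K$ and $K^*$. By Corollary \ref{disp2} and Lemma \ref{meas}(a), times $v>S$ in \eqref{nu} contribute $O(S^{-1/12})+o(1)$. Lemma \ref{disp} gives the same bound for $K$.

For $v\le S$ the shifts contribute $o(1)$, and the kernel is then a fixed continuous function. So we may replace the Hermitian components $f$ of $\hat w$, and those of $w$, by their cube averages. The error vanishes with the mesh. We choose $S\to\infty$ slowly enough as the mesh tends to zero.

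Let $\bar f,\bar f'$ be the operator averages and $\bar w,\bar w'$ the numerical ones. The difference of the bilinear terms is
\[
\int_0^S\bigl[I_v(\bar f-\bar w,\bar f')+I_v(\bar w,\bar f'-\bar w')\bigr]dv .
\]
The operators $\bar f'$ commute with each other, and with $\bar f$ up to $O(1/V)$. Move them to the left and diagonalize them. The second bound of Lemma \ref{disp} extends to a Hilbert space valued argument, and gives $C\beta_\cP$ with $C$ independent of $S$.
\end{proof}

Fix $t\in[s_1,T]$ and a profile with $t_0=t$. Define the matrices $O_k(s)_{\sigma\sigma'}=X^0_{k\sigma'}(t,s)^*X^0_{k\sigma}(t,s)$. Terms with discarded roots are omitted from averages.

\begin{proposition}\label{slice}
Let $R_k=\tau_{0,s_1}(O_k(s_1))-\tau_{0,s_0}(O_k(s_0))$. After discarding a negligible set of roots, for any two partitions $\cP,\cP'$ and any weights $|\zeta_k|\le1$, possibly depending on $\xi$,
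\[
\limsup_{L\to\infty}\Bigl(\E\sum_{P\in\cP'}|P|\,\Bigl\Vert\av_{k\in P}\zeta_kR_k\Bigr\Vert_{\rho_0}^2\Bigr)^{1/2}\le C\int_{s_0}^{s_1}\bigl(\beta_\cP(s)+\epsilon_\cP\bigr)ds .
\]
The constant does not depend on the partitions.
\end{proposition}

\begin{proof}
Divide the slice into steps $[s,s']$ of length between $h/2$ and $h$. Discard the roots which are not good. Discard also those within distance $N$ of a mode where the negligible error of Proposition \ref{fast} exceeds $h^2$ in some step. By Markov's inequality these form a negligible set.

In one step,
\begin{equation}\label{step}
\tau_{s,s'}(O_k(s'))-O_k(s)=(\tau_{s,s'}-\tilde\tau_{s,s'})(O_k(s'))+\int_s^{s'}\tilde\tau_{s,u}\bigl(Z_k^*X_k+X_k^*Z_k\bigr)du,
\end{equation}
where $Z$ has the sources \eqref{S} at time $u$. We suppress spin indices. By Proposition \ref{fast} and Lemma \ref{bounds}(b), the first term is
\[
(s'-s)(Z_k'^*X_k+X_k^*Z_k')+O(\Lambda^2h^{5/4}).
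\]
Here $Z'$ solves \eqref{Z} with the sources $-i(M_x-U_x(s))a_x$. The errors sum to $O(\Lambda^2h^{1/4})\to0$.

We apply $\tau_{0,s}$ to \eqref{step}. The two terms are then estimated in the states $\rho_s$ and $\rho_s\circ\tilde\tau_{s,u}$. By the first bound of Proposition \ref{fast}, $\beta_\cP$ of either state is $\beta_\cP(\rho_u,u)+o(1)$. Represent the state in question by a unit vector $\psi$. It remains to estimate the sources, and by linearity we treat them separately.

\emph{Making the sources private.} The operators $M_x$ and $\hat D_x$ are not private. For each $x$ and each monomial, replace the sum over quadruples by an unbiased average of $\lceil E_*\rceil$ independent samples. A quadruple is drawn with probability equal to its absolute weight divided by $C\log V$; with the remaining probability the sample is empty. On any fixed vector the variance is $O(\log^2V/E_*)$. The original $Z,Z'$ are the averages of the sampled ones.

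We claim that, outside an event of negligible probability, the samples of the modes in the tree of $k$ meet neither the rest of the tree nor those of other modes. A sample for $\hat D_x$ contains a given mode other than $x$ with probability $O(1/(\gamma V))$. A sample for $M_x$ lies in the $j$-th frequency block with probability $O(1/|j|)$. A coincidence involving two such samples makes $k$ irregular for the union of $[-E_*,E_*]$ and their two blocks. Lemma \ref{tree} now proves the claim. On the exceptional event we use the triangle inequality, which costs only $V^{o(1)}$.

\emph{Mean field sources.} Consider the sampled sources $(M_x-U_x)a_x$ at all depths and $(D_x-\hat D_x)a_x$ at depths $j<j_*$. Their coefficients commute with $X_k$ and $a_x$. Their seminorms on $X_k\psi$ are therefore bounded by $C$ times the norms of the coefficients on $\psi$.

Apply Lemma \ref{prop} with $\phi_k=\psi$, and with $\phi_k$ proportional to $X_k\psi$. By Lemma \ref{mf} and \eqref{pi}, the contribution to $Z_k^*X_k\psi$ and $X_k^*Z_k\psi$ has root mean square at most $C(\beta_\cP+\epsilon_\cP)+o(1)$. The same holds for $Z'$.

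\emph{The remaining sources.} These are small in every state. By Cauchy-Schwarz,
\begin{equation}\label{CS}
\Bigl\Vert\av_{k\in P}\zeta_k(Z_k^*X_k+X_k^*Z_k)\Bigr\Vert\le C_{\cP'}\sup_{\norm\phi=1}\bigl(\av_k|Z_k|_\phi^2\bigr)^{1/2}.
\end{equation}
We fix $\phi$ before sampling, and use Lemma \ref{prop} with $\phi_k=\phi$.

At depths $j<j_*$ the source is $(\hat D_x-\Sigma_x(t))a_x+O(1/g)$. Outside a set of starting times of length $E_*^{-1/2}$, its first part is tiny in mean square over $x$ and $t$, by Lemma \ref{mem}. Interpolation with \eqref{Sig} shows that it is tiny in $\norm\cdot_*$. At the root, Lemma \ref{mem} applies at the given $t$. The excluded starting times contribute at most $E_*^{-1/2}\log^CV$.

At depths $j_*\le j<N$ the source has norm $\norm\cdot_*$ at most $C\mu_j+\log^CV$. At depth $N$ the bound is $CgE_*$. By \eqref{pi} their total is tiny.

Sum over the steps and use Fatou's lemma to complete the proof.
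\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

We first evaluate truncated fields in the initial state. Let $t=t_0=\dots=t_{n_1-1}\ge\dots\ge t_{n-1}\ge0$ be fixed. Define $X^j(u,0)$ by \eqref{X} with $\chi_j=\mathbf 1(u\le t_j)$ for $j<n$ and $\chi_n=0$. Let $O_k$ be the corresponding matrix at time $t$.

\begin{lemma}\label{init}
With $C$ independent of $n$ and of the $t_j$,
\[
\limsup_{L\to\infty}\E\av_k\norm{\rho_0(O_k)-w(t,k)}\le C(CT)^{n_1}/n_1!\,.
\]
The variance in $\rho_0$ of $\av_{k\in P}\zeta_kO_k$ tends to zero for every cube $P$ and all $|\zeta_k|\le1$.
\end{lemma}

\begin{proof}
The state $\rho_0$ is a product over modes. The $O_k$ are bounded, and each shares modes with only $V^{o(1)}$ others. This gives the claim on the variance.

Define
\[
\Gamma^j(u,u')_{\sigma\sigma'}=\rho_0\bigl(X^j_{\sigma'}(u')^*X^j_\sigma(u)\bigr),\qquad\tilde\Gamma^j(u,u')_{\sigma\sigma'}=\rho_0\bigl(X^j_\sigma(u)X^j_{\sigma'}(u')^*\bigr).
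\]
Cross terms between different edges vanish by parity. For a single edge the three branches are independent. Hence $\Gamma_x^j(u,u')$ equals $G(u,0)w(0)G(u',0)^*$ plus
\begin{multline*}
g^{-2}\sum_e\int_0^{u\wedge t_j}\!dv\int_0^{u'\wedge t_j}\!dv'\,e^{iE_e(v-v')}\\
\times G(u,v)\,A\bigl(\tilde\Gamma^{j+1}_{k_2}(v',v),\Gamma^{j+1}_{k_3}(v,v'),\Gamma^{j+1}_{k_4}(v,v')\bigr)\,G(u',v')^* .
\end{multline*}
The same formula holds with $\Gamma,w$ and $\tilde\Gamma,\tilde w$ exchanged. Excluded edges change these functions by $O(1/g)$. By \eqref{F}, the edges with $|E_e|>E_0$ contribute an amount which vanishes as $E_0\to\infty$, uniformly in $L$.

For bounded, compactly supported $\varphi$ and continuous $F$,
\[
g^{-2}\sum_{e\ni k}\varphi(E_e)F(k_2,k_3,k_4)-\frac12\Bigl(\int\varphi\Bigr)\int\delta(\Omega)F\;\longrightarrow\;0
\]
in $\E\av_k|\cdot|$, if $F$ is symmetric in $k_3,k_4$. For trigonometric polynomials this follows from Lemma \ref{disc}, \eqref{tbar} and Corollary \ref{disp2}. It extends to continuous $F$ by Lemma \ref{count}(iii).

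We now argue by downward induction on $j$, letting first $L\to\infty$ and then $E_0\to\infty$. The limits of $\Gamma^j,\tilde\Gamma^j$ are continuous in $k$ and Lipschitz in the times. For such functions $\int_{-E_0}^{E_0}e^{iE(v-v')}dE$ converges to $2\pi\delta(v-v')$. Thus the equal-time limits satisfy \eqref{mild}, with level $j+1$ on the right side and the time integral stopped at $t_j$.

The map $A$ is multilinear and positive, hence monotone on positive matrices. It follows that $0\le\Gamma^j(u,u)\le w(u)$ and $0\le\tilde\Gamma^j(u,u)\le\tilde w(u)$ for the limits. Let $d_j(u)$ be the sum of the sup norms of the two differences. Then $d_{n_1}\le C$, and $d_j(u)\le C\int_0^ud_{j+1}$ for $j<n_1$ and $u\le t$. This proves the first claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The observables in the theorem are bounded, so the complement of $\cG$ and negligible sets of modes can be ignored.

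We show that $\beta_\cP(t)=0$ for all $\cP$ and all $t\le T$. For $t=0$ this is the law of large numbers. Suppose it holds up to a time $s_0$, and let $s_0<t\le\min(s_0+T_0,T)$. Divide $[0,s_0]$ into finitely many slices of length at most $T_0$, and fix $\delta>0$.

On $[s_0,t]$ use the profile with $n_0=0$. Then $O_k(t)=\hat w_k$. Proposition \ref{slice} replaces $\tau_{0,t}(\hat w_k)$ by $\tau_{0,s_0}(O_k(s_0))$, with error at most $C\int_{s_0}^t(\beta_\cP+\epsilon_\cP)$.

Next cut the fields at time $s_0$ at a fixed depth $n_1$, by setting $\chi_{n_1}=0$. The difference solves \eqref{Z} with the private source $Y-a$ at depth $n_1$. By Lemma \ref{prop} and \eqref{CS}, this changes the cube averages by at most $C_\cP2^{-n_1}$. Choose $n_1$ so that this error and the bound of Lemma \ref{init} are at most $\delta$.

The truncated field coincides with the field for the preceding slice at its upper endpoint. The profile for that slice has $t_j=t$ for $j<n_1$ and $t_j=s_0$ for $j\ge n_1$. Apply Proposition \ref{slice} there. Its constant now depends on $n_1$. However, $\beta$ vanishes on this slice for every partition, so by refining the partition on the right side we see that the error tends to zero.

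At the lower end of the slice, cut the fields at a depth $n_2>n_1$. By \eqref{pi} the error is at most $C(n_1,\cP)2^{-n_2}$, which is below $\delta$ for large $n_2$. Continue in this way down to time zero. We arrive at the fields of Lemma \ref{init}, having made a fixed number of errors of size $\delta$. Letting $\delta\to0$ gives
\[
\beta_\cP(t)\le C\int_{s_0}^t\bigl(\beta_\cP(s)+\epsilon_\cP\bigr)ds ,
\]
with $C$ independent of $\cP$.

By Gr\"onwall's lemma, $\beta_\cP(t)\le C\epsilon_\cP$. The quantity $\beta_\cP$ does not decrease when $\cP$ is refined, while $\epsilon_\cP\to0$. Hence $\beta_\cP(t)=0$, which completes the induction. Approximating $\varphi$ uniformly by functions constant on dyadic cubes gives \eqref{lim2}.

Now repeat the argument with arbitrary weights $|\zeta_k|\le1$. Since $\beta$ vanishes on $[0,T]$, we obtain
\[
\E\Bigl|\av_k\zeta_k\bigl(\rho_t(\hat w_k)-w(t,k)\bigr)_{\sigma\sigma'}\Bigr|\to0 .
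\]
The weights may depend on $\xi$. Choosing them as the conjugate phases of the differences gives \eqref{lim1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The observable commutes with $\mathcal N$ and with global spin rotations, hence with $H-H'$. Since $H-H'$ also commutes with $H'$, the two Hamiltonians evolve the observable in the same way. Its factors are bounded, so \eqref{lim2} allows us to replace them by their limits one at a time, from the right.
\end{proof}

\appendix
\section{Dispersive bounds for nearest neighbor hopping}

\begin{proposition}
For $d\ge3$, the function $\omega(k)=-\sum_{\nu=1}^d\cos(2\pi k^\nu)$ satisfies Assumption \ref{DR}.
\end{proposition}

\begin{proof}
We have $|p_t(x)|=\prod_\nu|J_{x_\nu}(t)|$, where $J_n$ is the Bessel function. We use the classical uniform bound
\[
|J_n(t)|\le Ct^{-1/4}\bigl(t^{1/3}+\bigl||n|-t\bigr|\bigr)^{-1/4},\qquad t\ge1,\ n\in\Z;
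\]
see, for example, \cite{BRV}. It gives $\sup_n|J_n(t)|\le Ct^{-1/3}$ and $\sum_n|J_n(t)|^6\le Ct^{-5/3}$. Therefore $\norm{p_t}_\infty\le C\br t^{-d/3}$ and $\norm{p_t}_6\le C\br t^{-5d/18}$.
\end{proof}

\end{document}
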